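\documentclass[10pt,envcountsame]{llncs}
\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amsmath,amssymb,enumerate}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ind}[1]{\mathbf{1}[#1]}
\newcommand{\cost}{\mathrm{cost}}

\begin{document}
\mainmatter
\title{Approximation Thresholds for\\ Unique Coverage and Radio Broadcast}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
We study the Unique Coverage Problem, which lies at the core of envy-free pricing: each of $m$ bidders desires a bundle of items, and we choose items so that as many bundles as possible contain exactly one chosen item. Serving all bidders in few such rounds is a special case of the Radio Broadcast Problem. Simple algorithms have ratio $\ln m+1$ for the first problem and $O(\log^2\nu)$ for the second, on networks with $\nu$ vertices. Under assumptions stronger than $\mathrm{P}\neq\mathrm{NP}$, Guruswami and Lee proved a lower bound of $\log^{1-\varepsilon}m$ for the first, and Elkin and Kortsarz proved a lower bound of $\Omega(\log\nu)$ for the second. We close both gaps. It is NP-hard to approximate Unique Coverage within $(1-\varepsilon)\ln m$, for every $\varepsilon>0$, and it is NP-hard to tell whether a broadcast can be done in $3$ rounds or needs $\Omega(\log^2\nu)$ rounds.
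\end{abstract}

\section{Introduction}

A seller who posts a single price list for all of her customers faces a conflict: a choice that earns money from one customer may ruin a sale to another. How hard it is to resolve this conflict depends on how the customers decide what to buy.

Suppose that there are $n$ items and $m$ bidders. In the Max-Buying Problem~\cite{RusmevichientongRG06,AggarwalFMZ04}, a bidder takes the most expensive item that she can afford, so one more affordable item never reduces her payment. Fernandes and Schouery~\cite{FernandesS13} obtained an $e/(e-1)$-approximation for this problem, even with limited supply. They also surveyed the Min-Buying and Envy-Free Pricing Problems, in which offers do interfere with each other. For those problems, the known ratios were logarithmic, and the lower bounds were weaker and depended on strong assumptions. In this paper we determine the cost of such interference in its simplest form.

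Let every bidder $b$ desire a bundle $S_b$ of items. In the \textbf{Unique Coverage Problem}, we choose a set of items, and $b$ is \emph{served} if exactly one item of $S_b$ is chosen. The goal is to serve as many bidders as possible. Demaine et al.~\cite{DemaineFHS08} proposed this problem in order to understand envy-free pricing for single-minded bidders~\cite{GuruswamiHKKKM05}. It is the restriction to prices $0$ and $1$ of the \textbf{Unit-Budget Pricing Problem}, where $b$ buys $S_b$ if its total price is at most $1$ and the goal is to maximize the profit. They also proposed the \textbf{Low-Coverage Problem}, where a bundle with several chosen items has a reduced, but possibly positive, value.

One may instead wish to serve all bidders in few rounds, with a new set of items in each round. This leads to the \textbf{Radio Broadcast Problem}~\cite{ChlamtacK85}, in which a message has to reach all $\nu$ vertices of a network, and a vertex hears it only when exactly one of its neighbors transmits.

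Chlamtac and Weinstein~\cite{ChlamtacW91} showed how to serve a fraction of about $1/\ln m$ of the bidders, and derived an $O(\log^2\nu)$-approximation for Radio Broadcast. Alon et al.~\cite{AlonBLP91} proved, by the probabilistic method, that some networks of radius $2$ need $\Omega(\log^2\nu)$ rounds. Guruswami and Trevisan~\cite{GuruswamiT05} gave an $e$-approximation for instances of Unique Coverage in which all bidders can be served at once.

Regarding the hardness of Unique Coverage, Demaine et al.~\cite{DemaineFHS08} proved a lower bound of $\log^{c}m$, for some $c>0$, if NP has no subexponential-time randomized algorithms. They reached $\Omega(\log m)$ under a specific hypothesis on balanced bipartite independent sets. Later, Guruswami and Lee~\cite{GuruswamiL17} proved a lower bound of $\log^{1-\varepsilon}m$ if NP has no quasi-polynomial-time algorithms, and NP-hardness within $\Omega(\log\Delta)$ for bundles of size at most a constant $\Delta$. For pricing problems in which the bidders may have different budgets, nearly logarithmic lower bounds are due to Chalermsook et al.~\cite{ChalermsookCKK12}.

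For Radio Broadcast, Elkin and Kortsarz proved a lower bound of $\Omega(\log\nu)$ on the ratio~\cite{ElkinK04} and of $\Omega(\log^2\nu)$ on the additive error~\cite{ElkinK05}, both unless NP has randomized algorithms that run in time $N^{O(\log\log N)}$. To our knowledge, it was not known where the best ratio lies between $\log\nu$ and $\log^2\nu$.

\subsection{Our Results}

We determine the approximability of Unique Coverage and of Radio Broadcast. All of our reductions are deterministic and take polynomial time.

For the Unique Coverage Problem, we prove that it is NP-hard to distinguish instances where a fraction $1-\varepsilon$ of the bidders can be served from instances where only a fraction $(1+\varepsilon)/\ln m$ can. So the threshold is $\ln m$, including the leading constant. The same instances give the threshold of Unit-Budget Pricing. They also show that the threshold of Low-Coverage is
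\[
  \frac{\ln m}{\sum_{t\ge1}\varphi(t)/t}
\]
whenever the series converges, where $\varphi(t)$ is the value of a bundle with $t$ chosen items. If bundle sizes and item demands are bounded by a large constant $\Delta$, then all of this holds with $\Delta$ in place of $m$.

For the Radio Broadcast Problem, we prove that it is NP-hard to distinguish networks that need at most $3$ rounds from networks that need $\Omega(\log^2\nu)$ rounds, even for radius $2$. So the best possible ratio is $\Theta(\log^2\nu)$, unless $\mathrm{P}=\mathrm{NP}$.

Both results come from one construction. Each bundle has a small part, which is meant to serve the bidder, and a large part, which tests a Label Cover solution. A correct solution avoids the large part. If there is no good solution, then a choice that uses the small part almost always meets the large part too. We are thus free to make the large parts imitate any set system that is hard to serve, and a correct solution is not affected by this. For Radio Broadcast, we imitate an explicit version of the networks of Alon et al., which we construct here.

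The rest of the text goes as follows. Section~\ref{sec:model} defines the problems and Sect.~\ref{sec:test} analyzes the test. The results on Unique Coverage and on Radio Broadcast are in Sects.~\ref{sec:unique} and~\ref{sec:radio}, and Sect.~\ref{sec:final} has some closing comments. Appendix~\ref{sec:omitted} proves the matching upper bounds.

\section{Model and Notation}\label{sec:model}

We write $H_r=1+1/2+\cdots+1/r$, and $p(S)=\sum_{i\in S}p_i$ for a vector $p$.

\begin{definition}
A \emph{market} has a set $I$ of $n$ items, a set $B$ of $m$ bidders and a nonempty \emph{bundle} $S_b\subseteq I$ for each $b\in B$. Different bidders may have the same bundle. A set $A\subseteq I$ \emph{serves} $b$ if $|A\cap S_b|=1$. The market has \emph{degree at most $\Delta$} if every bundle has at most $\Delta$ items and every item is desired by at most $\Delta$ bidders.
\end{definition}

The next definition lets us treat the three one-round problems together.

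\begin{definition}
A \emph{payoff} is a non-negative function $\varphi$, with domain $\Z_{\ge0}$ or $\R_{\ge0}$, that satisfies $\varphi(t)=t$ for $t\le1$ and is non-increasing for $t\ge1$. We call it \emph{integral} or \emph{real}, according to the domain. Its \emph{mass} is, respectively,
\[
  \sigma(\varphi)=\sum_{t\ge1}\frac{\varphi(t)}{t}
  \qquad\mbox{or}\qquad
  \sigma(\varphi)=\int_0^\infty\frac{\varphi(t)}{t}\,dt .
\]
A \emph{pricing} for $\varphi$ is a vector $p$ indexed by $I$ with entries in the domain of $\varphi$. Its \emph{value} is $\sum_{b\in B}\varphi(p(S_b))$.
\end{definition}

Note that $\varphi(t)\le\min\{1,t\}$ and $\sigma(\varphi)\ge1$. Low-Coverage is the problem of maximizing the value for a fixed integral payoff. There it suffices to consider pricings in $\{0,1\}^I$, since lowering a larger entry to $1$ does not decrease the value. Unique Coverage and Unit-Budget Pricing correspond to the integral and the real payoff that vanish for $t>1$. Both have mass $1$.

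\begin{definition}
In the \emph{Radio Broadcast Problem}, we are given a connected graph with $\nu$ vertices and a source, which is the only informed vertex at first. In each round, a set of informed vertices transmits, and every vertex with exactly one transmitting neighbor becomes informed. The goal is to inform all vertices in the minimum number of rounds.
\end{definition}

Our reductions start from the following problem.

\begin{definition}
An instance of \emph{Label Cover} has a bipartite multigraph $(U,V,E)$ with no isolated vertices, a set $\Sigma$ of labels and, for each edge $e$, a map $\pi_e:\Sigma\to\Sigma\cup\{\bot\}$. A labeling $f:U\cup V\to\Sigma$ \emph{satisfies} $e=(u,v)$ if $\pi_e(f(u))=f(v)$. The \emph{value} of the instance is the largest fraction of edges satisfied by a labeling, and its \emph{size} is $N=\max\{|E|,|\Sigma|\}$.
\end{definition}

\begin{theorem}\label{thm:lc}
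It is NP-hard to distinguish Label Cover instances of value $1$ from instances of value at most $1/D$, in each of the following cases.
\begin{enumerate}[(a)]
\item $D=\lceil(\ln N)^c\rceil$, for any constant $c>0$ \textup{\cite{MoshkovitzR10,DinurS14}}.
\item $D\ge2$ is any fixed integer, and $|\Sigma|$ and all degrees are at most $D^{c_0}$, where $c_0$ is an absolute constant \textup{\cite{Raz98,Feige98}}.~\qed
\end{enumerate}
\end{theorem}

Part (b) is the parallel repetition theorem applied to 3SAT with five occurrences of each variable. We call the two kinds of instances \emph{yes-instances} and \emph{no-instances}, and we assume that $N$ is large enough whenever needed.

Before using an instance, we always replace each vertex of $U$ by $D$ twins, each with a copy of its edges and maps. This does not change the value, because twins have the same best label for any labeling of $V$. Afterwards $|U|\le|E|\le DN$, and
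\begin{equation}\label{eq:spread}
\mbox{for all $u$ and $v$, at most a fraction $1/D$ of the edges at $v$ go to $u$.}
\end{equation}

\section{A Test for Label Cover}\label{sec:test}

Let $q$ be a prime. We identify $\Sigma$ with a subset of $\F_q^\ell$, for the least possible $\ell\ge1$, and let $\mathcal{H}$ be the set of affine maps from $\F_q^\ell$ to $\F_q$. Then $|\mathcal{H}|\le q^2|\Sigma|$ and, for a uniformly random $h\in\mathcal{H}$, the values $h(\beta)$ with $\beta\in\Sigma$ are uniform and pairwise independent. (Bounded independence was also used by Guruswami and Lee~\cite{GuruswamiL17} to keep their reduction small.)

\begin{definition}
For $v\in V$ and $h\in\mathcal{H}$, the \emph{test set} $R(v,h)$ consists of the pairs $(u,a)\in U\times\Sigma$ for which there is an edge $e=(u,v)$ with $\pi_e(a)=\bot$ or $h(\pi_e(a))=0$.
\end{definition}

\begin{lemma}\label{lem:complete}
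If a labeling $f$ satisfies all edges and $h(f(v))\neq0$, then $R(v,h)$ contains no pair of the form $(u,f(u))$.
\end{lemma}
\begin{proof}
For every edge $e=(u,v)$, we have $\pi_e(f(u))=f(v)$. \qed
\end{proof}

In a no-instance, on the other hand, one cannot put much weight on the neighbors of $v$ while keeping the test set light. For $w:U\times\Sigma\to\R_{\ge0}$, let $w(u)=\sum_{a}w(u,a)$.

\begin{lemma}\label{lem:sound}
Consider a no-instance and any $w:U\times\Sigma\to\R_{\ge0}$. If $e=(u,v)\in E$ and $h\in\mathcal{H}$ are chosen uniformly and independently, then
\[
  \E\big[\min\{1,w(u)\}\cdot\ind{w(R(v,h))\le1}\big]\le\frac{6q}{D}.
\]
\end{lemma}
\begin{proof}
Let $\hat w(u,a)=w(u,a)/\max\{1,w(u)\}$, so that $\sum_a\hat w(u,a)=\min\{1,w(u)\}$. For $v\in V$ and $\beta\in\Sigma\cup\{\bot\}$, define
\[
  \mu_v(\beta)=\frac{1}{\deg v}\sum_{e=(u,v)}\ \sum_{a:\,\pi_e(a)=\beta}\hat w(u,a).
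\]
Let $x_v=\sum_{\beta\in\Sigma\cup\{\bot\}}\mu_v(\beta)$ and $\alpha_v=\max_{\beta\in\Sigma}\mu_v(\beta)$. Note that $x_v$ is the expectation of $\min\{1,w(u)\}$ given $v$. As $h$ is independent of $e$, the quantity to be bounded is the expectation over $v$ of $x_v\,\Prob_h(w(R(v,h))\le1)$.

Label each $u$ at random, using label $a$ with probability at least $\hat w(u,a)$, and give each $v$ a label that attains $\alpha_v$. The expected fraction of satisfied edges is at least $\E[\alpha_v]$. Hence $\E[\alpha_v]\le1/D$.

Now fix $v$ and consider the random variable
\[
  Y=\mu_v(\bot)+\sum_{\beta\in\Sigma}\mu_v(\beta)\,\ind{h(\beta)=0}.
\]
The coefficient of $\hat w(u,a)$ in $Y$ is zero unless $(u,a)\in R(v,h)$, and it is at most $1/D$ by~\eqref{eq:spread}. Thus $w(R(v,h))\le1$ implies $Y\le1/D$. The mean $y$ of $Y$ is at least $x_v/q$. By pairwise independence, its variance is at most $\sum_{\beta\in\Sigma}\mu_v(\beta)^2/q\le\alpha_vy$.

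If $y\le2/D$, then $x_v\le2q/D$. Otherwise, Chebyshev's inequality gives
\[
  x_v\,\Prob_h(Y\le1/D)\le qy\,\Prob_h(Y\le y/2)\le qy\cdot\frac{4\alpha_v}{y}=4q\alpha_v.
\]
In both cases $x_v\,\Prob_h(w(R(v,h))\le1)\le2q/D+4q\alpha_v$, and it remains to take the expectation over $v$. \qed
\end{proof}

\section{A Threshold for Unique Coverage}\label{sec:unique}

We will make many copies of $U\times\Sigma$ and let each bidder apply the test to a set of copies. These sets will have many different sizes, so that no pricing suits most of them. The use of many sizes goes back to Alon et al.~\cite{AlonBLP91} and Demaine et al.~\cite{DemaineFHS08}. To obtain the right constant, we need a list of sets that is not much longer than the number of copies.

Fix integers $r\ge2$ and $d\ge1$. Let $X=\Z_r^d$ be the set of \emph{copies} and let $W=d(H_r-1)$. A \emph{seed} is a copy $c\in X$ together with an ordering $(\rho_1,\dots,\rho_r)$ of $\Z_r$ in which $\rho_1=0$. For a seed, and for $1\le t\le d$ and $1\le j\le r$, let
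\[
  C_{t,j}=\big\{x\in X:\ x_t-c_t\in\{\rho_1,\dots,\rho_j\}\mbox{ and }x_i=c_i\mbox{ for all }i>t\big\}.
\]
These sets form a chain,
\[
  \{c\}=C_{1,1}\subset\cdots\subset C_{1,r}=C_{2,1}\subset\cdots\subset C_{2,r}=C_{3,1}\subset\cdots\subset C_{d,r}=X.
\]

\begin{definition}
The list $\mathcal{P}$ of \emph{probes} has $r!/j$ occurrences of the pair $(c,C_{t,j})$ for each seed, each $1\le t\le d$ and each $2\le j\le r$.
\end{definition}

So $|\mathcal{P}|=r^d\,(r-1)!\,r!\,W$. A uniformly random probe has a uniformly random seed and, independently, has indices $(t,j)$ with probability $1/(jW)$.

\begin{lemma}\label{lem:scales}
Let $\varphi$ be a payoff and let $z$ be a vector indexed by $X$ with entries in the domain of $\varphi$. If $(c,C)$ is a uniformly random probe, then $\E[\varphi(z(C))]\le\sigma(\varphi)/W$.
\end{lemma}
\begin{proof}
For $s>0$, let $\psi(s)=\varphi(s)/s$ if $\varphi$ is real and $\psi(s)=\varphi(\lceil s\rceil)/\lceil s\rceil$ if $\varphi$ is integral. Let $\psi(0)=1$. Then $\psi$ is non-increasing, its integral is $\sigma(\varphi)$, and $\varphi(s)=s\psi(s)$ on the domain of $\varphi$.

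Choose a random seed and write $Z_{t,j}=z(C_{t,j})$. For a fixed $t$, the sequence $(c_t+\rho_1,\dots,c_t+\rho_r)$ is a uniformly random ordering of $\Z_r$, independent of $c_{t+1},\dots,c_d$. The set $C_{t,j}$ splits into $j$ slices according to the coordinate $x_t$. Given this set, each slice is equally likely to be $C_{t,j}\setminus C_{t,j-1}$. Therefore, for $j\ge2$,
\[
  \E\big[(Z_{t,j}-Z_{t,j-1})\,\psi(Z_{t,j})\big]=\frac1j\,\E[\varphi(Z_{t,j})].
\]
For every seed, the intervals $(Z_{t,j-1},Z_{t,j}]$ are pairwise disjoint, because the sets form a chain. Since $\psi$ is non-increasing, we conclude that
\[
  W\,\E[\varphi(z(C))]=\E\Big[\sum_{t=1}^{d}\sum_{j=2}^{r}(Z_{t,j}-Z_{t,j-1})\,\psi(Z_{t,j})\Big]\le\int_0^\infty\psi(s)\,ds,
\]
which is the claimed bound. \qed
\end{proof}

We can now describe the market. Its set of items is $I=X\times U\times\Sigma$. For each edge $e=(u,v)$, each $h\in\mathcal{H}$ and each occurrence of a probe $(c,C)$, there is a bidder with bundle
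\begin{equation}\label{eq:bundle}
  S(e,h,c,C)=\big(\{c\}\times\{u\}\times\Sigma\big)\ \cup\ \big(C\times R(v,h)\big).
\end{equation}

\begin{lemma}\label{lem:market}
For a yes-instance, some set of items serves at least $(1-1/q)m$ bidders. For a no-instance and any payoff $\varphi$, every pricing has value at most
\[
  \Big(\frac{\sigma(\varphi)}{W}+\frac{6q}{D}\Big)m.
\]
\end{lemma}
\begin{proof}
If $f$ satisfies all edges, choose the items $(x,u,f(u))$ for all $x\in X$ and $u\in U$. By Lemma~\ref{lem:complete}, whenever $h(f(v))\neq0$, the only chosen item in the bundle~\eqref{eq:bundle} is $(c,u,f(u))$. This happens for a fraction $1-1/q$ of the bidders.

Consider now a no-instance and a pricing $p$. For a bidder with bundle $S=S(e,h,c,C)$, let $w_c=p(c,\cdot,\cdot)$ and $Z=p(C\times R(v,h))$. Then $Z\le p(S)\le Z+w_c(u)$. If $Z>1$, we have $\varphi(p(S))\le\varphi(Z)$. If $Z\le1$, then $\varphi(Z)=Z$, so
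\[
  \varphi(p(S))\le\min\{1,p(S)\}\le\varphi(Z)+\min\{1,w_c(u)\}.
\]
In this second case we also have $w_c(R(v,h))\le1$, because $c\in C$. Hence, in both cases,
\[
  \varphi(p(S))\le\varphi(Z)+\min\{1,w_c(u)\}\cdot\ind{w_c(R(v,h))\le1}.
\]
We average this over the bidders. For fixed $e$ and $h$, the first term has average at most $\sigma(\varphi)/W$, by Lemma~\ref{lem:scales} with $z_x=p(\{x\}\times R(v,h))$. For a fixed probe, the second term has average at most $6q/D$, by Lemma~\ref{lem:sound}. \qed
\end{proof}

\begin{theorem}\label{thm:unique}
For every $0<\varepsilon<1$, it is NP-hard to distinguish between the following two kinds of markets.
\begin{enumerate}[(i)]
\item Some set of items serves at least $(1-\varepsilon)m$ bidders.
\item For every payoff $\varphi$, every pricing has value at most $(1+\varepsilon)\,\sigma(\varphi)\,m/\ln(m+n)$.
\end{enumerate}
For every sufficiently large constant $\Delta$, the same holds for markets of degree at most $\Delta$, with $\ln\Delta$ in place of $\ln(m+n)$.
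\end{theorem}
\begin{proof}
Let $\eta>0$ be small in terms of $\varepsilon$. Fix a prime $q\ge1/\eta$ and an integer $r\ge2$ with $H_r-1\ge(1-\eta)\ln r$. We will choose $d$ and $D$ so that $6q/D\le\eta/W$. By Lemma~\ref{lem:market}, a yes-instance then gives~(i), while for a no-instance every pricing has value at most
\begin{equation}\label{eq:value}
  \frac{(1+\eta)\,\sigma(\varphi)\,m}{W}\le\frac{1+\eta}{1-\eta}\cdot\frac{\sigma(\varphi)\,m}{d\ln r}.
\end{equation}

For the first statement, use Theorem~\ref{thm:lc}(a) with $D=\lceil(\ln N)^2\rceil$, and let $d=\lceil(3/\eta)\log_rN\rceil$. As $W=O(\log N)$, the condition $6q/D\le\eta/W$ holds for large $N$. Also, $m=|\mathcal{P}||E||\mathcal{H}|$ and $n=r^d|U||\Sigma|$ are both $O(r^dN^2\log^3N)$. So, for large $N$,
\[
  m+n\le r^dN^3\le r^{(1+\eta)d}=N^{O(1/\eta)}.
\]
Thus the reduction takes polynomial time and $d\ln r\ge\ln(m+n)/(1+\eta)$, which turns~\eqref{eq:value} into~(ii).

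For the second statement, let $d=\lfloor(\log_r\Delta)/(1+\eta)\rfloor$ and use Theorem~\ref{thm:lc}(b) with $D=\lceil6qW/\eta\rceil=O(d)$. After the twins are added, $|\Sigma|$ and all degrees are at most $\Lambda=D^{c_0+1}$. Every bundle has at most $r^d\Lambda^2$ items. An item $(x,u,a)$ belongs to $S(e,h,c,C)$ only if the endpoint of $e$ in $V$ is adjacent to $u$, so it is desired by at most $|\mathcal{P}||\mathcal{H}|\Lambda^2$ bidders. Both quantities are $r^d$ times a polynomial in $d$, hence at most $r^{(1+\eta)d}\le\Delta$ when $\Delta$ is large. Finally, $d\ln r\ge(\ln\Delta)/(1+2\eta)$ for large $\Delta$, and we apply~\eqref{eq:value} again. \qed
\end{proof}

These bounds are matched by random sampling. The method is known~\cite{ChlamtacW91,DemaineFHS08}, and we include a proof in Appendix~\ref{sec:omitted} to establish the leading constants.

\begin{lemma}\label{lem:upper}
The following can be found in deterministic polynomial time.
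\begin{enumerate}[(a)]
\item A set of items that serves at least $m/H_m$ bidders.
\item For a fixed $\varepsilon>0$ and a fixed integral payoff $\varphi$ of finite mass, a pricing in $\{0,1\}^I$ of value at least $m\big/\big((1+\varepsilon)(\ln\Delta)/\sigma(\varphi)+O(1)\big)$, where $\Delta\le m$ is the largest number of bidders that desire the same item.~\qed
\end{enumerate}
\end{lemma}

As no pricing has value larger than $m$, we obtain the following thresholds.

\begin{corollary}\label{cor:unique}
Unless $\mathrm{P}=\mathrm{NP}$, the best polynomial-time approximation ratio is, asymptotically and up to a factor $1\pm\varepsilon$ for every $\varepsilon>0$,
\begin{enumerate}[(a)]
\item $\ln m$ for Unique Coverage and for Unit-Budget Pricing;
\item $(\ln m)/\sigma(\varphi)$ for Low-Coverage with any payoff $\varphi$ of finite mass.
\end{enumerate}
For markets of degree at most a large constant $\Delta$, the same holds with $\Delta$ in place of $m$.~\qed
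\end{corollary}

In a market of degree at most $\Delta$, a supply of $\Delta$ copies of each item never runs out. So the lower bound $(1-\varepsilon)\ln\Delta$ applies also to Unit-Budget Pricing with supply limited to $\Delta$.

\section{A Threshold for Radio Broadcast}\label{sec:radio}

Theorem~\ref{thm:unique} only shows that $\Omega(\log m)$ rounds may be needed to serve all bidders, and its yes-instances leave some bidders unserved. We first deal with the number of rounds, by replacing the probes with a stronger family of sets.

Alon et al.~\cite{AlonBLP91} showed that a suitable random family cannot be served in $o(\log^2 m)$ rounds. As in their proof, we choose a good scale, avoid the sets that are small at this scale and meet the others twice. The additional work is to do so with only $O(\log|X|)$ random bits, so that all outcomes can be listed.

\begin{lemma}\label{lem:family}
Given an integer $L\ge25$, one can construct, in deterministic time $2^{O(L)}$, a family $\mathcal{C}$ of subsets of a set $X$ of size $2^L$ with the following property. For all $T_1,\dots,T_k\subseteq X$ with $k\le L^2/1000$, and all $G\subseteq X$ with $|G|\ge|X|/2$, there is $C\in\mathcal{C}$ such that $C\cap G\neq\emptyset$ and $|C\cap T_i|\neq1$ for every $i$.
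\end{lemma}
\begin{proof}
\emph{The family.} Let $X=\{\xi_1,\dots,\xi_{2^L}\}$ be the field with $2^L$ elements. A \emph{scale} is an integer $l$ with $L/2<l\le L$. For a scale $l$, affine maps $f_0,f_1:X\to X$ and an index $1\le t\le2^L$, define the \emph{cell}
\[
  K_t=\big\{x\in X:\ f_0(x)+\xi_tf_1(x)\in\{\xi_1,\dots,\xi_{2^{L-l}}\}\big\}.
\]
If $f_0$ and $f_1$ are uniform and independent, then the affine maps $f_0+\xi_tf_1$ are uniform and pairwise independent. So the cells are pairwise independent. Moreover, for each $t$, the events $x\in K_t$ are pairwise independent and have probability $\gamma=2^{-l}$.

Let $\cost(t)$ be the least integer $j\ge0$ with $t\le2^jL$, and let $\mathcal{J}$ consist of the sets of indices of total cost at most $L$. There are $L$ indices of cost $0$ and at most $2^{j-1}L$ indices of cost $j\ge1$. Hence
\[
  |\mathcal{J}|\le4^L\prod_t\big(1+4^{-\cost(t)}\big)\le4^L\,2^L\exp\Big(\sum_{j\ge1}2^{j-1}4^{-j}L\Big)\le16^L.
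\]
The family $\mathcal{C}$ consists of the sets $\bigcup_{t\in J}K_t$, for all choices of $l$, $f_0$, $f_1$ and $J\in\mathcal{J}$. Since $\mathcal{J}$ is closed under taking subsets, it can be listed in time $2^{O(L)}$, and so can $\mathcal{C}$.

\smallskip\noindent
\emph{Choosing the scale.} Let $T_1,\dots,T_k$ and $G$ be given. Reorder the sets greedily, so that
\[
  r_i=|T_i\setminus(T_1\cup\dots\cup T_{i-1})|=\min_{j\ge i}|T_j\setminus(T_1\cup\dots\cup T_{i-1})|,
\]
and let $\kappa_i=\max_{j\le i}r_j$. For a scale $l$, let $\lambda_i=\kappa_iL\,2^{-l}$. We call $i$ \emph{small} if $\lambda_i\le1$ and \emph{large} otherwise. For a fixed $i$, the values $\lambda_i$ add up to at most $2$ over the scales where $i$ is small, and the values $1/\lambda_i$ add up to at most $2$ over the other scales. There are at least $L/2$ scales, so we can fix one with
\begin{equation}\label{eq:scale}
  \sum_{i\ \mathrm{small}}\lambda_i+\sum_{i\ \mathrm{large}}\frac1{\lambda_i}\le\frac{8k}{L}\le\frac{L}{125}.
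\end{equation}

The small indices form a prefix of $1,\dots,k$. Let $T^*$ be the union of the corresponding sets. Then $|T^*|=\sum_{i\ \mathrm{small}}r_i$, and~\eqref{eq:scale} gives $\gamma|T^*|\le1/125\le1/4$.

If $i$ is large, then $\kappa_i=r_j$ for some large $j\le i$, and the greedy order gives
\[
  |T_i\setminus T^*|\ge|T_i\setminus(T_1\cup\dots\cup T_{j-1})|\ge r_j=\kappa_i.
\]
Also $\kappa_i>2^l/L\ge1$, so $\kappa_i\ge2$. Thus $T_i\setminus T^*$ can be split into two parts, each with at least $\kappa_i/3$ elements. We call these parts \emph{targets}. The set $G\setminus T^*$, which has at least $2^{L-1}-2^{l-2}\ge2^{l-2}$ elements, is one more target. It is enough to find $C\in\mathcal{C}$ that avoids $T^*$ and meets every target.

\smallskip\noindent
\emph{Meeting the targets.} Choose $f_0$ and $f_1$ at random. We say that a cell \emph{catches} a target $Q$ if it meets $Q$ and avoids $T^*$, and we denote the probability of this event by $\mu_Q$. Take $Q'\subseteq Q$ with $\min\{|Q|,2^{l-2}\}$ elements. For $x\in Q'$, the probability that $x$ is the only element of $Q'\cup T^*$ in a given cell is at least $\gamma(1-\gamma|Q'|-\gamma|T^*|)\ge\gamma/2$. These events are disjoint, so
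\[
  \mu_Q\ge\frac12\min\Big\{\gamma|Q|,\frac14\Big\}.
\]
Therefore $1/(\mu_QL)$ is at most $6/\lambda_i+8/L$ if $Q$ comes from $T_i$, and at most $8/L$ if $Q=G\setminus T^*$. By~\eqref{eq:scale} and because $L\ge25$,
\begin{equation}\label{eq:targets}
  \sum_Q\frac1{\mu_QL}\le\frac{12L}{125}+\frac{8(2k+1)}{L}\le0.112\,L+\frac8L\le\frac L8.
\end{equation}

As the cells are pairwise independent, Chebyshev's inequality shows that none of $K_1,\dots,K_t$ catches $Q$ with probability at most $1/(\mu_Qt)$. Taking $t=2^L$ and using~\eqref{eq:targets}, the probability that some target is never caught is at most $L^2/(8\cdot2^L)<1/4$.

If $Q$ is caught, let $\tau_Q$ be the index of the first cell that catches it, and let $J$ be the set of all these indices. We have $\cost(\tau_Q)>j$ only if $2^jL<2^L$ and the first $2^jL$ cells fail to catch $Q$. So the expected total cost of $J$ is at most
\[
  \sum_Q\sum_{j\ge0}\frac1{\mu_Q2^jL}\le\frac L4.
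\]
By Markov's inequality, $J\notin\mathcal{J}$ with probability at most $1/4$. Hence, for some $f_0$ and $f_1$, every target is caught and $J\in\mathcal{J}$. The set $\bigcup_{t\in J}K_t$ is then in $\mathcal{C}$, avoids $T^*$ and meets every target. \qed
\end{proof}

To serve every bidder of a yes-instance, we take $q=2$ and use two disjoint sets of items, one tested with $h$ and the other with $h+1$. A correct labeling always passes one of the two tests.

\begin{theorem}\label{thm:rounds}
There is a constant $\delta>0$ for which it is NP-hard to distinguish between the following two kinds of markets.
\begin{enumerate}[(i)]
\item There are two sets of items such that every bidder is served by one of them.
\item For any collection of at most $\delta\ln^2(m+n)$ sets of items, some bidder is served by none of them.
\end{enumerate}
\end{theorem}
\begin{proof}
Use Theorem~\ref{thm:lc}(a) with $D=\lceil(\ln N)^3\rceil$, and let $q=2$. Let $L=\lceil\log_2N\rceil$, let $k=\lfloor L^2/1000\rfloor$, and take $X$ and $\mathcal{C}$ from Lemma~\ref{lem:family}. The set of items is $\F_2\times X\times U\times\Sigma$. For each $e\in E$, $h\in\mathcal{H}$, $C\in\mathcal{C}$ and $c\in C$, there is a bidder with bundle
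\[
  \bigcup_{s\in\F_2}\{s\}\times S(e,h+s,c,C),
\]
where $S$ is defined by~\eqref{eq:bundle}. This market is built in polynomial time. In particular, $k\ge\delta\ln^2(m+n)$ for an absolute constant $\delta>0$ and large $N$.

Suppose that $f$ satisfies all edges. For $s\in\F_2$, let $A_s$ consist of the items $(s,x,u,f(u))$ with $x\in X$ and $u\in U$. Given a bidder $(e,h,c,C)$ with $e=(u,v)$, choose $s$ such that $h(f(v))+s\neq0$. By Lemma~\ref{lem:complete}, the only item of $A_s$ in her bundle is $(s,c,u,f(u))$. This proves~(i).

Consider now a no-instance and any sets of items $A_1,\dots,A_k$. Given $e=(u,v)$ and $h$, we call $x\in X$ \emph{bad} if there are $i$ and $s$ such that $A_i$ meets $\{s\}\times\{x\}\times\{u\}\times\Sigma$ but does not meet $\{s\}\times\{x\}\times R(v,h+s)$.

Fix $x$, $i$ and $s$, and choose $e$ and $h$ at random. The map $h+s$ is uniform in $\mathcal{H}$. So Lemma~\ref{lem:sound}, applied to $w(u,a)=\ind{(s,x,u,a)\in A_i}$, shows that these $i$ and $s$ make $x$ bad with probability at most $12/D$. Hence each $x$ is bad with probability at most $24k/D$, which is at most $1/2$ for large $N$. We fix $e=(u,v)$ and $h$ for which the set $G$ of copies that are not bad has size at least $|X|/2$.

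Let $T_i$ be the set of copies $x$ such that $A_i$ meets $\{s\}\times\{x\}\times R(v,h+s)$ for some $s$. By Lemma~\ref{lem:family}, there are $C\in\mathcal{C}$ and $c\in C\cap G$ with $|C\cap T_i|\neq1$ for every $i$. Consider the bidder $(e,h,c,C)$ and any $i$.

If $|C\cap T_i|\ge2$, then her bundle has at least two items of $A_i$. If $C\cap T_i=\emptyset$, then $A_i$ avoids $\{s\}\times C\times R(v,h+s)$ for both values of $s$. Since $c$ is in $C$ and is not bad, $A_i$ also avoids $\{s\}\times\{c\}\times\{u\}\times\Sigma$ for both values of $s$, so her bundle has no item of $A_i$. Thus no $A_i$ serves this bidder, which proves~(ii). \qed
\end{proof}

\begin{corollary}\label{cor:radio}
It is NP-hard to distinguish instances of the Radio Broadcast Problem that need at most $3$ rounds from instances that need $\Omega(\log^2\nu)$ rounds, even if every vertex is within distance $2$ of the source. Unless $\mathrm{P}=\mathrm{NP}$, the best polynomial-time approximation ratio for this problem is $\Theta(\log^2\nu)$.
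\end{corollary}
\begin{proof}
Take a market from Theorem~\ref{thm:rounds}. The graph has a source, a vertex for each item and a vertex for each bidder, so $\nu=1+n+m$. The source is adjacent to all items, and each bidder is adjacent to the items of her bundle.

In case~(i), the source informs the items in one round, and the two sets inform all bidders in two more rounds. In any schedule, a bidder becomes informed only in a round whose set of transmitting items serves her. So, in case~(ii), more than $\delta\ln^2(\nu-1)$ rounds are needed. The matching upper bound, for all graphs, is the algorithm of Chlamtac and Weinstein~\cite{ChlamtacW91}. \qed
\end{proof}

\section{Final Remarks}\label{sec:final}

We showed that the classical sampling algorithms for Unique Coverage and for Radio Broadcast are optimal unless $\mathrm{P}=\mathrm{NP}$, the first up to lower-order terms and the second up to a constant factor.

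The promises in our theorems cannot be strengthened much. If a single set serves all bidders, then the algorithm of Guruswami and Trevisan~\cite{GuruswamiT05} serves a constant fraction of them, and its repeated use serves everybody in $O(\log m)$ rounds. So one cannot take $\varepsilon=0$ in Theorem~\ref{thm:unique}(i), nor replace two sets by one in Theorem~\ref{thm:rounds}(i). Our reductions also depend on a second chosen item being harmful, and they say nothing about monotone buying rules such as Max-Buying.

Some questions remain. The constant $\delta$ in Theorem~\ref{thm:rounds} is very small, while repeating Lemma~\ref{lem:upper}(a) takes at most $H_m\ln m+1$ rounds, and it would be interesting to find the right leading constant. For Low-Coverage with a payoff of infinite mass, we do not know the threshold. Finally, the test of Sect.~\ref{sec:test} can be combined with any family of sets of copies, so it may turn other extremal constructions into hardness results.

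\begin{thebibliography}{99}

\bibitem{AggarwalFMZ04}
Aggarwal, G., Feder, T., Motwani, R., Zhu, A.: Algorithms for multi-product pricing. In: Proc. ICALP (2004)

\bibitem{AlonBLP91}
Alon, N., Bar-Noy, A., Linial, N., Peleg, D.: A lower bound for radio broadcast. J. Comput. Syst. Sci. 43(2) (1991)

\bibitem{ChalermsookCKK12}
Chalermsook, P., Chuzhoy, J., Kannan, S., Khanna, S.: Improved hardness results for profit maximization pricing problems with unlimited supply. In: Proc. APPROX, LNCS 7408, pp. 73--84 (2012)

\bibitem{ChlamtacK85}
Chlamtac, I., Kutten, S.: On broadcasting in radio networks: problem analysis and protocol design. IEEE Trans. Commun. 33(12) (1985)

\bibitem{ChlamtacW91}
Chlamtac, I., Weinstein, O.: The wave expansion approach to broadcasting in multihop radio networks. IEEE Trans. Commun. 39(3) (1991)

\bibitem{DemaineFHS08}
Demaine, E.D., Feige, U., Hajiaghayi, M., Salavatipour, M.R.: Combination can be hard: approximability of the unique coverage problem. SIAM J. Comput. 38(4) (2008)

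\bibitem{DinurS14}
Dinur, I., Steurer, D.: Analytical approach to parallel repetition. In: Proc. STOC (2014). arXiv:1305.1979

\bibitem{ElkinK04}
Elkin, M., Kortsarz, G.: Logarithmic inapproximability of the radio broadcast problem. J. Algorithms 52(1) (2004)

\bibitem{ElkinK05}
Elkin, M., Kortsarz, G.: Polylogarithmic additive inapproximability of the radio broadcast problem. SIAM J. Discrete Math. 19(4) (2005)

\bibitem{Feige98}
Feige, U.: A threshold of $\ln n$ for approximating set cover. J. ACM 45(4) (1998)

\bibitem{FernandesS13}
Fernandes, C.G., Schouery, R.C.S.: Approximation algorithms for the max-buying problem with limited supply. arXiv:1309.7955 (2013)

\bibitem{GuruswamiHKKKM05}
Guruswami, V., Hartline, J.D., Karlin, A.R., Kempe, D., Kenyon, C., McSherry, F.: On profit-maximizing envy-free pricing. In: Proc. SODA (2005)

\bibitem{GuruswamiL17}
Guruswami, V., Lee, E.: Nearly optimal NP-hardness of unique coverage. SIAM J. Comput. 46(3) (2017)

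\bibitem{GuruswamiT05}
Guruswami, V., Trevisan, L.: The complexity of making unique choices: approximating 1-in-$k$ SAT. In: Proc. APPROX (2005)

\bibitem{MoshkovitzR10}
Moshkovitz, D., Raz, R.: Two-query PCP with subconstant error. J. ACM 57(5) (2010)

\bibitem{Raz98}
Raz, R.: A parallel repetition theorem. SIAM J. Comput. 27(3) (1998)

\bibitem{RusmevichientongRG06}
Rusmevichientong, P., Van Roy, B., Glynn, P.W.: A nonparametric approach to multiproduct pricing. Oper. Res. 54(1) (2006)

\end{thebibliography}

\appendix

\section{Omitted Proofs}\label{sec:omitted}

\begin{proof}[of Lemma~\ref{lem:upper}]
Order a set of $M$ items uniformly at random. For a subset $S$, let $Y_i$ be the number of elements of $S$ among the first $i$ items. Given the set of the first $i$ items, each of them is equally likely to be the last. So, for $1\le t\le|S|$, the $t$-th element of $S$ is at position $i$ with probability $(t/i)\,\Prob(Y_i=t)$. Adding over $i$, we get
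\begin{equation}\label{eq:prefix}
  \sum_{i=1}^{M}\frac{\Prob(Y_i=t)}{i}=\frac1t .
\end{equation}

For part (a), keep one item of each bundle and discard the items that were not kept, so that $M\le m$ items remain. By~\eqref{eq:prefix} with $t=1$, there is $i$ such that a uniformly random set of $i$ kept items serves at least $m/H_M\ge m/H_m$ bidders in expectation. We try every $i$ and apply the method of conditional expectations. The probabilities involved are hypergeometric and can be computed in polynomial time.

For part (b), let $\sigma=\sigma(\varphi)$ and let $\eta>0$ be small. Fix $g\ge2$ such that $\sum_{t\le g}\varphi(t)/t\ge(1-\eta)\sigma$. Let $\varphi'$ agree with $\varphi$ up to $g$ and vanish afterwards. Suppose that $m_1$ bidders have fewer than $g$ items in their bundles, and let $m_2=m-m_1$. Choosing each item independently with probability $1/g$ serves at least $m_1/(eg)$ bidders in expectation.

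If $m_2>0$, we build a second solution. Keep $g$ items from the bundle of each of the other $m_2$ bidders, so that $M\le gm_2$ items remain. Restricted to the kept items, these $m_2$ bundles have total size at most $M\Delta$. So at least $(1-\eta)m_2$ of them have size between $g$ and $F=g\Delta/\eta$.

Let $S$ be one of these restricted bundles and let $i_0=\lfloor\eta M/F\rfloor$. Since $\E[\varphi'(Y_i)]\le\E[Y_i]\le iF/M$, identity~\eqref{eq:prefix} gives
\[
  \sum_{i=i_0+1}^{M}\frac{\E[\varphi'(Y_i)]}{i}\ge(1-\eta)\sigma-\frac{i_0F}{M}\ge(1-2\eta)\sigma .
\]
Also, $\sum_{i=i_0+1}^{M}1/i\le1+\ln(F/\eta)$. Hence, for some $i$, a uniformly random set of $i$ kept items has expected value at least $(1-3\eta)\sigma m_2/(1+\ln(F/\eta))$, even under $\varphi'$.

Both solutions can be derandomized by conditional expectations. The better of the two has value at least $m$ divided by
\[
  eg+\frac{1+\ln(g\Delta/\eta^2)}{(1-3\eta)\sigma},
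\]
which is at most $(1+\varepsilon)(\ln\Delta)/\sigma+O(1)$ if $\eta$ is small enough. \qed
\end{proof}

\end{document}
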